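\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{Dissipative Euler flows as inviscid limits\\ of smooth Navier--Stokes solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Buckmaster and Vicol asked whether H\"older continuous weak solutions of the 3D Euler equations are inviscid limits of Leray--Hopf, or suitable, solutions of the Navier--Stokes equations. We settle this question in the class of flows that do not depend on $x_3$. Such an Euler flow is a strong limit of smooth unforced Navier--Stokes flows with the same symmetry if and only if its horizontal energy is constant and its vertical velocity obeys the local entropy inequalities. We also construct a flow of this kind that loses energy. Thus there are H\"older continuous dissipative Euler flows which are strong inviscid limits of smooth solutions, with no force.
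\end{abstract}

\section{Introduction}

We study the limit $\nu\to0$ in the unforced incompressible Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t u+\dv(u\otimes u)+\nabla p=\nu\Delta u,\qquad \dv u=0,
\end{equation}
on $\T^3\times[0,1]$, where $\T=\R/\Z$. All velocity fields have zero spatial mean. If $u=(v,\theta)$ does not depend on $x_3$, then the horizontal velocity $v$ solves the same equations on $\T^2$, and the vertical velocity solves
\begin{equation}\label{AD}
\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta .
\end{equation}
For $\nu>0$, smooth data of this form have global smooth solutions. These are suitable, and they are the only Leray--Hopf solutions with their data. For $\nu=0$ we single out the following class.

\begin{definition}\label{def}
A continuous weak solution $u=(v,\theta)$ of the Euler equations, independent of $x_3$, is \emph{admissible} if $\|v(t)\|_{L^2}$ is constant and, for every convex $\Xi\colon\R\to\R$,
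\begin{equation}\label{entropy}
\partial_t\Xi(\theta)+\dv\big(v\,\Xi(\theta)\big)\le0\qquad\text{in }\mathcal D'(\T^2\times(0,1)).
\end{equation}
\end{definition}

The total energy of an admissible solution is nonincreasing.

\subsection{Previous works}

Onsager predicted that turbulence at infinite Reynolds number is described by H\"older continuous Euler flows that dissipate energy. Convex integration produces such flows \cite{DS,Is,BDSV}, but does not connect them to viscous fluids. Buckmaster and Vicol \cite[Theorem 1.3]{BV} proved that every H\"older continuous Euler flow is a strong limit in $C_tL^2_x$ of weak solutions of \eqref{NS}, bounded in $C_tH^\beta_x$. Those solutions need not obey the energy inequality. The corresponding statement for Leray--Hopf or suitable solutions was posed in \cite{BV} as an open problem.

Anomalous dissipation is known for passive scalars \cite{CCS,AV,EL}, even when the advecting field is a weak Euler solution \cite{BSW}. Through \eqref{AD}, it is also known for the Navier--Stokes equations with a viscosity-dependent force \cite{BD,BCCDS,CP}. The force is what makes the prescribed stirring field solve the equations. Without force, enhanced dissipation was obtained in \cite{JY}. The recent nonuniqueness results for Leray--Hopf solutions \cite{ABC,HWY,HQSZ} concern a fixed viscosity.

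In two dimensions there is an obstruction \cite{CLNS,LMP}. By the main theorem of \cite{LMP}, if Navier--Stokes solutions on $\T^2$ with $\nu\to0$ converge strongly in $L^1_tL^2_x$, and their data converge strongly in $L^2$, then the limit conserves energy.

\subsection{Main results}

For flows independent of $x_3$, this obstruction and \eqref{entropy} are the only ones.

\begin{theorem}[{\bf Characterization of inviscid limits}]\label{T1}
Let $0<\alpha<1$, and let $u\in C^\alpha(\T^3\times[0,1])$ be a weak solution of the Euler equations that is independent of $x_3$. The following are equivalent.
\begin{enumerate}
\item[(i)] $u$ is the limit in $C_tL^2_x$ of a sequence of smooth $x_3$-independent solutions of \eqref{NS} with $\nu\to0$.
\item[(ii)] $u$ is admissible.
\item[(iii)] There is $\beta>0$ such that, for every sufficiently small $\nu>0$, \eqref{NS} has a smooth $x_3$-independent solution with $\|u^\nu-u\|_{C_tH^\beta_x}\le\nu^\beta$.
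\end{enumerate}
\end{theorem}

\begin{theorem}[{\bf A dissipative H\"older continuous limit}]\label{T2}
For some $\alpha>0$ there is an admissible solution $u\in C^\alpha(\T^3\times[0,1])$ with $\|u(1)\|_{L^2}<\|u(0)\|_{L^2}$. It is therefore the limit in $C_tH^\beta_x$ of smooth solutions $u^\nu$ of \eqref{NS}, and
\[
\lim_{\nu\to0}2\nu\int_0^1\|\nabla u^\nu\|_{L^2}^2\,dt=\|u(0)\|_{L^2}^2-\|u(1)\|_{L^2}^2>0 .
\]
\end{theorem}

Statement (iii) is the conclusion of \cite[Theorem 1.3]{BV}, with smooth solutions in place of weak ones. As in that theorem, the data $u^\nu(0)$ depend on $\nu$. We do not treat Euler flows that depend on all three variables, and for them the question remains open. The exponent $\beta$, and the exponent $\alpha$ in Theorem~\ref{T2}, are small, and the $u^\nu$ are not shown to be bounded in a H\"older space.

The proof replaces the force by a mechanism stored in the initial data. We represent the horizontal vorticity by many small vortices. One fast vortex pair of small energy bounces between them, and its impacts transmit the Reynolds stress. A topological argument selects data for which the pair follows a prescribed itinerary. All scales, including the viscous one, are powers of a single parameter. This allows the same flow to stretch the vertical velocity down to the viscous scale in a logarithmic number of turnover times.

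Several ideas come from earlier work. Controllability of ideal flows by small forces is due to Shnirelman \cite{Sh}, and control of point vortices by one externally driven vortex to Dorsz and Glass \cite{DG}. Steering slow variables by the itinerary of a fast chaotic system appears in \cite{BG}. Our confinement lemma is a viscous version of arguments of Marchioro--Pulvirenti \cite{MP} and Meyer \cite{Me}. Section~\ref{s:scalar} uses half-turns as in \cite{De}, sawtooth shears as in \cite{ELM}, the fluctuation--dissipation relation \cite{DE}, and maximal function estimates as in \cite{CD}. Section~\ref{s:example} uses the temporal correctors of \cite{CL}, and an iterated homogenization in the spirit of \cite{AV,BSW}.

\section{Outline of the construction}

\subsection{Parameters and notation}

We identify $\R^2$ with $\mathbb C$, so that $\nabla^\perp=i\nabla$. Let $G$ be the mean-zero Green function of $-\Delta$ on $\T^2$, and let $K=-i\nabla G$. Near the origin $K$ differs from $K_0(x)=i/(2\pi\bar x)$ by a smooth odd field. Norms $\|\cdot\|_p$ are taken in space, and the norm $\|f\|_{\Lip}$ includes $\|f\|_\infty$. We write $\mathcal R$ for the symmetric inverse divergence of \cite{DS}, a Fourier multiplier of order $-1$.

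Each construction has one large parameter. A chain $a_1\gg a_2\gg\cdots$ means that each $a_k$ is comparable to a fixed negative power of that parameter, with exponent chosen sufficiently large after the previous ones. We round these numbers so that the ratios that need to be integers are integers.

We use smooth solutions on $\T^2$ of the Euler--Reynolds system
\begin{equation}\label{ER}
\partial_tV+\dv(V\otimes V+R)+\nabla p=0,\qquad\dv V=0 ,
\end{equation}
with $R$ symmetric. Put $D_t=\partial_t+V\cdot\nabla$. If $w=\nabla^\perp\Psi$, then $V+w$ solves \eqref{ER} with stress
\begin{equation}\label{stir}
R-w\otimes w-\mathcal R\big(\nabla^\perp D_t\Psi+2\,w\cdot\nabla V\big),\qquad\text{where}\quad w\cdot\nabla V_k=-\dv(\Psi\nabla^\perp V_k).
\end{equation}
The \emph{labels based at $t_0$} are the solution $\Phi$ of $D_t\Phi=0$, $\Phi(t_0)=\Id$. If $\Psi=\psi(t,\Phi)$, then $D_t\Psi=(\partial_t\psi)(t,\Phi)$, and along trajectories of $V+w$ the label obeys $\dot y=\nabla^\perp\psi(t,y)$.

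\subsection{The main propositions}

The first proposition removes a small stress at a logarithmic cost in energy.

\begin{proposition}\label{P1}
There is an absolute constant $C_*\ge2$ with the following property. Let $(V,R)$ solve \eqref{ER} on an interval $[t_0,t_1]$ of length at most one. Let $M>0$, $\rho=M+\curl V$, $\Lambda\ge C_*$ and $\Lambda^{-1}\le\delta\le1$. Assume that
\[
\|V\|_{C^6_{t,x}}+\|R\|_{C^6_{t,x}}+M\le\Lambda,\qquad\rho\ge\Lambda^{-1},\qquad\sup_t\|R\|_1+\osc_t\|V\|_2^2\le\delta .
\]
Then the unforced planar equations with $\nu=\Lambda^{-C_*}$ have a solution $v^\nu$, smooth for $t>t_0$, such that on $[t_0,t_1-\Lambda^{-1}]$
\begin{equation}\label{close}
\|v^\nu-V\|_2^2\le C\delta\log\Lambda,\qquad\|v^\nu-V\|_1\le\Lambda^{-2}.
\end{equation}
Moreover $v^\nu=K*(\omega_1+\omega_2)$, where $\omega_1\ge0$, $\|\omega_2\|_1\le C$, $\omega_1+|\omega_2|\le\Lambda^C$, and
\begin{equation}\label{weak}
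\Big|\int f(\omega_1-\rho)\Big|+\Big|\int f\omega_2\Big|\le\Lambda^{-20}\|f\|_{\Lip}.
\end{equation}
\end{proposition}

The second proposition chooses $V$ so that the vertical velocity behaves as prescribed.

\begin{proposition}\label{P2}
Let $(v,\theta)\in C^\alpha$ be admissible. There is $c>0$ such that, for all large $\Lambda$ and $\ell=\Lambda^{-c}$, the following holds. There are $V,R,M$ on $[\ell,1-\ell]$ satisfying the hypotheses of Proposition~\ref{P1} with $\delta=C\ell^{\alpha/2}$, and $\|V-v\|_\infty\le\delta$. For the resulting $v^\nu$, equation \eqref{AD} has a solution with $|\theta^\nu|\le C$ and
\[
\|\theta^\nu(t)-\theta(t)\|_1\le C\ell^{\alpha/8}\qquad\text{for }\ell\le t\le1-2\ell .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{T1}}

Clearly (iii) implies (i). Assume (i). The horizontal energy is constant by the theorem of \cite{LMP} quoted above. For smooth, convex and Lipschitz $\Xi$ we have $\partial_t\Xi(\theta^\nu)+\dv(v^\nu\Xi(\theta^\nu))\le\nu\Delta\Xi(\theta^\nu)$, and this passes to the limit. Since $\theta$ is bounded, \eqref{entropy} follows for all convex $\Xi$.

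Assume (ii). Subtract from $\theta^\nu$ its mean, which is $O(\ell^{\alpha/8})$. The two propositions give a solution $u^\nu=(v^\nu,\theta^\nu)$ of \eqref{NS} that is smooth on $[2\ell,1-2\ell]$ and satisfies $\|u^\nu-u\|_2\le\Lambda^{-c'}$ there, for some $c'>0$. We have $\|v^\nu\|_{H^1}+\|v^\nu\|_\infty\le\Lambda^C$. The inequalities
\[
\nu\int\|\nabla\theta^\nu\|_2^2\,dt\le C,\qquad\frac d{dt}\|\nabla\theta^\nu\|_2^2\le\nu^{-1}\|v^\nu\|_\infty^2\|\nabla\theta^\nu\|_2^2
\]
then give $\|\theta^\nu\|_{H^1}\le\Lambda^C$ for $t\ge2\ell$.

The field $(1-4\ell)u^\nu(2\ell+(1-4\ell)t)$ solves \eqref{NS} on $[0,1]$ with viscosity $(1-4\ell)\Lambda^{-C_*}$, and this number takes every small positive value as $\Lambda$ varies. The change of time adds $O(\ell^\alpha)$ to the error in $L^2$. Interpolating between $L^2$ and $H^{\alpha/2}$ gives (iii). \qed

\section{Vortex billiards}\label{s:billiard}

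\subsection{Concentrated vortices}

For points $Z=(z_a)$ with circulations $\Gamma_a$, put
\[
X_a(Z)=\sum_{b\ne a}\Gamma_bK(z_a-z_b),\qquad H(Z)=\sum_{a<b}\Gamma_a\Gamma_bG(z_a-z_b).
\]
Let $f_a(0)$ be the uniform probability density on the disc $B(z_a(0),\eps)\subset\R^2$. Let $v^\nu$ be the planar Navier--Stokes solution whose datum is $K$ convolved with the periodization of $\sum\Gamma_af_a(0)$. Let $f_a$ solve $\partial_tf_a+v^\nu\cdot\nabla f_a=\nu\Delta f_a$ on $\R^2$, and define $z_a(t)=\int xf_a\,dx$. These paths depend continuously on their initial points.

\begin{lemma}\label{L:conf}
Let $P$ be large, $\eps\le P^{-C}$ and $\nu=\eps^5$. Suppose there are at most $P$ vortices, with $P^{-1}\le|\Gamma_a|\le P$. On any interval $[0,t^*]\subset[0,P]$ on which the $z_a$ are $P^{-1}$-separated in $\T^2$,
\[
\int|x-z_a|^2f_a\le C\eps^2,\qquad|\dot z_a-X_a(Z)|\le\eps,\qquad|H(Z(t))-H(Z(0))|\le\eps .
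\]
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{Three vortices}

Consider point vortices $p,q,z$ in the plane, with circulations $\gamma,-\gamma,\kappa\gamma$, where $\kappa>0$ is small. Write
\[
m=\tfrac12(p+q),\qquad D=\tfrac12(p-q)=i|D|e^{i\vartheta},\qquad\zeta=\zeta_1+i\zeta_2=(z-m)/D .
\]
On its own, the pair $p,q$ moves with velocity $\gamma e^{i\vartheta}/(4\pi|D|)$. With $ds=\gamma\,dt/(4\pi|D|^2)$, the point vortex equations give
\begin{equation}\label{three}
\frac{d\zeta}{ds}=i\Big(1+\frac{4(1+\kappa\zeta_1)}{\bar\zeta^2-1}\Big),\qquad\frac1D\frac{dD}{ds}=\frac{2i\kappa}{1-\bar\zeta^2}.
\end{equation}
The first right-hand side equals $i(1+\kappa\zeta_1)\nabla\mathfrak h$, where
\[
\mathfrak h(\zeta)=\kappa^{-1}\log(1+\kappa\zeta_1)+2\log\Big|\frac{\zeta-1}{\zeta+1}\Big| .
\]
So $\mathfrak h$ is conserved. The impulse $\kappa z+2D$ is conserved too. Comparing the two equations in \eqref{three}, we find
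\begin{equation}\label{turn}
\frac{d\vartheta}{ds}=\frac{\kappa}{2(1+\kappa\zeta_1)}\Big(1-\frac{d\zeta_2}{ds}\Big).
\end{equation}
Thus the pair keeps turning for as long as it carries $z$ along.

\subsection{One bounce}

We apply Lemma~\ref{L:conf} to a pair $p,q$ with circulations $\pm\gamma$, and at most $1/g$ \emph{slow} vortices. From now on $Z,X_a,H$ refer to the slow vortices only. We assume that $g\le\Gamma_a\le\kappa_0\gamma$ and $\gamma\le1/g$, where $\kappa_0$ is a small absolute constant. We fix small lengths $\sigma$ and $\varrho$ with $g\le\varrho\le\sigma^3$, take $g\gg d\gg\eps$, and put $Y=d^{-1/2}$ and $P=d^{-2}$. The notation $O_*$ hides a power of $1/g$ that does not depend on the exponent of $d$. The initial centers depend continuously on a parameter.

An \emph{edge} $e$ is a segment of length at most $102$ from a slow vortex to a $\Z^2$-translate of a slow vortex. We regard its length $|e|$ as a function of $Z$. The edge is \emph{$\sigma$-clear} if all translates of slow vortices, other than its endpoints, are at distance at least $\sigma$ from it.

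The pair \emph{arrives} at $z_a$ if the variable $\zeta$, formed with $z=z_a$, satisfies $\zeta_2=-Y$ and $|\zeta_1|\le10$. At an arrival we let $\hat Z$ be $Z$ with $z_a$ replaced by $z_a+2\gamma D/\Gamma_a$. Fix a number $H_0$ and put
\[
\pp(Z)=\gamma d\exp\big(-2\pi(H(Z)-H_0)/\gamma^2\big).
\]
We always start at an arrival, with $Z$ $\sigma/2$-separated and $2\gamma|D|=\pp(Z)\asymp\gamma d$. Conservation of the Hamiltonian of all the vortices, given by Lemma~\ref{L:conf}, then implies
\begin{equation}\label{size}
\log\frac{2\gamma|D|}{\pp(Z)}=O_*(Y^{-1})+O\Big(\sum_a\frac{\Gamma_a}\gamma|G(p-z_a)-G(q-z_a)|\Big).
\end{equation}

A \emph{continuum} is a compact connected metric space. We use a standard consequence of boundary bumping. If a continuous real function on a continuum takes the values $c_1<c_2$, then its range on some subcontinuum is exactly $[c_1,c_2]$.

\begin{lemma}\label{L:bounce}
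Let $Z^*$ be $\sigma$-separated, and let $e$ be a $\sigma$-clear edge of $Z^*$ from $z_a$ to a translate of $z_b$. Let $\mathcal G$ be a compact set of parameters on which the pair arrives at $z_a$ at a continuous time $t_-\le P/2$, all vortices having been $P^{-1}$-separated until then. Assume that at time $t_-$ the direction $e^{i\vartheta}$ is within $\sigma$ of a fixed vector, and
\begin{equation}\label{tol}
|\hat Z-Z^*|_\infty\le3\varrho,\qquad|H(\hat Z)-H_0|\le2\gamma^2 .
\end{equation}
Then there are a compact $\mathcal G'\subset\mathcal G$ and a continuous time $t_+$ on $\mathcal G'$ at which the pair arrives at $z_b$, with direction within $\sigma$ of that of $e$. The separation persists on $[t_-,t_+]$, the slow vortices move by $O_*(d)$, and $|D|\asymp d$. With the right-hand sides evaluated at $\hat Z(t_-)$,
\begin{equation}\label{step}
\begin{aligned}
t_+-t_-&=2\pi\gamma^{-2}\pp\,|e|+O_*(d^{3/2}),\\
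\hat z_c(t_+)-\hat z_c(t_-)&=\pp\,\big(2\pi\gamma^{-2}|e|\,X_c+i\Gamma_c^{-1}\nabla_c|e|\big)+O_*(d^{3/2})\qquad\text{for all }c.
\end{aligned}
\end{equation}
Every continuum in $\mathcal G$ on which $\zeta_1(t_-)$ takes both values $\pm10$ contains a continuum in $\mathcal G'$ on which $\zeta_1(t_+)$ takes both values $\pm10$.
\end{lemma}

\begin{proof}
\emph{Scattering.} Let $\kappa=\Gamma_a/\gamma$, and let $s=0$ at $t_-$. Suppose for the moment that $s\le10Y$, $|\zeta_2|\le Y$, $|\zeta_1|\le20$, $|\mathfrak h|\le12$ and $|D|\asymp d$. Then $\zeta$ stays a fixed distance from $\pm1$, and $\nabla\mathfrak h$ is bounded. The other vortices and the smooth part of $K$ produce a field of Lipschitz norm $O_*(1)$ near the three points. Hence \eqref{three} and \eqref{turn} hold with errors $O_*(d^2Y)$, and $\mathfrak h$ changes by $O_*(d)$. The elapsed time is $O_*(d^2Y)=O_*(d^{3/2})$, and this also bounds the change of $\hat Z$. Initially $|\mathfrak h|\le11$, while $|\mathfrak h|>12$ on $|\zeta_1|=20$. By \eqref{size} we have $|D|\asymp d$. Finally, $d\zeta_2/ds\ge3/4$ whenever $|\zeta|\ge5$. A continuity argument shows that our provisional assumptions hold until $s=10Y$, or until the first time $s_{\rm out}$ at which $\zeta_2=Y$. That crossing is transversal, so $\min(s_{\rm out},10Y)$ is continuous on $\mathcal G$.

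Let $\mathcal C\subset\mathcal G$ be a continuum as in the last assertion. If $\zeta_1(t_-)=10$, the orbit cannot reach the line $\zeta_1=5$, on which $\mathfrak h\le5$. So $s_{\rm out}\le3Y$, and $\arg(\zeta-1)$ changes by approximately $\pi$. If $\zeta_1(t_-)=-10$, it changes by approximately $-\pi$. Whenever $s_{\rm out}<10Y$, this change is continuous in the parameter and close to an odd multiple of $\pi$. Therefore $s_{\rm out}\ge10Y$ somewhere on $\mathcal C$, and $s_{\rm out}$ has range $[5Y,9Y]$ on a subcontinuum. There, by \eqref{turn},
\[
\vartheta(s_{\rm out})-\vartheta(0)=\tfrac\kappa2(s_{\rm out}-2Y)+O(\kappa^2Y)+o(1).
\]
So the outgoing angle covers an interval of length at least $\kappa Y>100$. Let $\vartheta_e$ be the direction of $e$ in $Z^*$, and let $\sigma'=\sigma/1000$. On a further subcontinuum, $\vartheta(s_{\rm out})-\vartheta_e$ has range $[-\sigma',\sigma']$ modulo $2\pi$.

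\emph{Flight.} Consider any parameter with $s_{\rm out}\le9Y$ and $|\vartheta(s_{\rm out})-\vartheta_e|\le\sigma'$ modulo $2\pi$. At the exit, $m-z_a=Y|D|e^{i\vartheta}+O(d)$. Let $r$ be the distance from $m$ to the nearest translate of a slow vortex. While $r\ge cYd$,
\[
\frac{|\dot D|}{|D|}=O_*(r^{-2}),\qquad\dot m=\frac{\gamma e^{i\vartheta}}{4\pi|D|}+O_*(r^{-1}),\qquad\dot z_c=X_c+O_*(dr^{-2}).
\]
Follow the pair until the first time $t_+$ at which
\[
\xi:=\operatorname{Re}\big((z_b-m)e^{-i\vartheta}\big)-Y|D|
\]
vanishes, where $z_b$ denotes the endpoint of $e$. As long as $D$ is nearly constant, $m$ moves on a nearly straight line with speed $\asymp\gamma/d$. It recedes from $z_a$, approaches $z_b$, and stays $\sigma/2$ away from all other translates. Hence $\int r^{-2}dt=O_*(Y^{-1})$. So $D$ changes by a relative amount $O_*(Y^{-1})$, which justifies the assumption that it is nearly constant. Also $\int|\dot z_c-X_c|\,dt=O_*(d^{3/2})$.

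On the first half of the flight $\xi>0$. On the second half $\dot\xi=-(1+o(1))\gamma/(4\pi|D|)$. Thus $t_+$ is continuous. At that time $\zeta_2=-Y$ and $\zeta_1=\operatorname{Im}((z_b-m)e^{-i\vartheta})/|D|$. At the two extreme outgoing angles the numerator has opposite signs, and its size is at least $c\sigma^2$. So a subcontinuum has $\zeta_1(t_+)$ ranging over $[-10,10]$.

Let $\mathcal G'$ be the set of parameters considered in the flight for which $|\zeta_1(t_+)|\le10$. It is compact. On it the pair travels from within $CYd$ of $z_a$ to within $CYd$ of $z_b$. By \eqref{size}, $2\gamma D=i\pp\,(e/|e|)(1+O_*(Y^{-1}))$ throughout the flight. This gives the flight time. It also gives the corrections $\mp2\gamma D/\Gamma_c$ in passing from $\hat z_a$ to $z_a$ and from $z_b$ to $\hat z_b$. These are the terms in \eqref{step}.
\end{proof}

\section{The horizontal velocity}\label{s:horizontal}

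We prove Proposition~\ref{P1} on an interval $[0,T]$. The parameters are
\[
\Lambda^{-1}\gg r\gg N^{-1},\qquad b=N^{-30}\gg\Delta\gg\varsigma\gg\sigma\gg\varrho\gg g\gg d\gg\eps .
\]
Exponents in the expression $N^C$ are absolute, and $o(\cdot)$ refers to $\Lambda\to\infty$. We put $\gamma^2=C_0\delta$ with $C_0$ large.

\subsection{The carriers}

By changing the pressure we replace $R$ by $\mathring R+2(|\mathring R|^2+\Lambda^{-2})^{1/2}\Id$, where $\mathring R$ is its trace-free part. Then $\tilde R=4R-(\tr R)\Id$ is positive definite, and $\int\tr R\le C\delta$. Put $F=-\dv R$ and $W=V+iF/\rho$. The curl of \eqref{ER} says that $\partial_t\rho+\dv(\rho W)=0$. Also $\int\rho W=0$.

Let $z_0,\dots,z_N$ be trajectories of $W$, started at independent points with law $\rho(0)/M$, and let $\Gamma=M/N$. At time $t$ they are independent with law $\rho(t)/M$. With positive probability, for all $t$ and all $f$,
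\begin{equation}\label{LLN}
\Big|\Gamma\sum_{j=1}^Nf(z_j)-\int f\rho\Big|\le\Lambda^CN^{-1/9}\|f\|_{\Lip},\qquad\sum_{j\ne k}|z_j-z_k|^{-3/2}\le\Lambda^CN^2 .
\end{equation}
For the first bound, apply Hoeffding's inequality with deviation $N^{-1/3}$ to the Fourier modes of degree at most $N^{1/9}$, on a time grid of mesh $1/N$. Then approximate $f$ by a trigonometric polynomial of that degree. For the second, distances change by at most a factor two in time $\Lambda^{-C}$, so Markov's inequality is needed at only $\Lambda^C$ times. We fix such paths. They are $N^{-2}$-separated.

Let $\Gamma'=b^{2/3}$. Translate all the paths by a common vector $c(t)$, with $c(0)=0$, so that $\Gamma\sum_{j=1}^Nz_j+4\Gamma'z_0$ is constant. Since $\int\rho W=0$, we have $|\dot c|\le\Lambda^CN^{-1/9}$, and \eqref{LLN} persists.

There is no vortex at $z_0$. We create a quiet spot there by adding four vortices of circulation $\Gamma'$ at points $z_0+bw_k(t)$, with $w_k$ near $i^k$. These and $z_1,\dots,z_N$ are the \emph{carriers}. Let $U=\sum_j\Gamma_jK(\cdot-z_j)$ be their velocity field. We require
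\begin{equation}\label{quiet}
\sum_kw_k=0,\qquad U(z_0)=\dot z_0,\qquad\nabla U(z_0)=-i\Omega,\qquad\text{where }\Omega=\tfrac12(M+4\Gamma').
\end{equation}
Near $z_0$ the field $U$ has divergence zero and curl $-2\Omega$, so the last condition says that its strain vanishes. Up to constants and conjugation, the four vortices contribute $b^{-1/3}\sum w_k^{-1}$ to the velocity and $b^{-4/3}\sum w_k^{-2}$ to the strain. All other terms are at most $\Lambda^CN^4$. The map $w\mapsto(\sum w_k,\sum w_k^{-1},\sum w_k^{-2})$ vanishes at $w_k=i^k$ and has complex rank three there. The implicit function theorem therefore solves \eqref{quiet}. The resulting paths have $C^2$ norm at most $N^C$, and their momentum $\sum\Gamma_jz_j$ is constant.

Split $K$ and $G$ at distance $r^2$. Use the first bound in \eqref{LLN} for the far parts and the second for the near parts. This gives $\Gamma\sum_{j\le N}|X_j-V(z_j)|\le\Lambda^Cr$ and
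\begin{equation}\label{Hconst}
\big|H-\tfrac12\|V\|_2^2\big|\le\Lambda^Cr .
\end{equation}
To move a carrier along its path one must apply the force $F_j=-i\Gamma_j(\dot z_j-X_j)$. On the four added vortices this force is $O(b^{1/3})$. Hence
\begin{equation}\label{force}
\sum_jF_j=0,\qquad\sum_j\Big|F_j-\mathbf 1_{j\le N}\frac{\Gamma F(z_j)}{\rho(z_j)}\Big|\le\Lambda^Cr .
\end{equation}

\subsection{Forces along edges}

Fix a time. An edge between carriers is \emph{good} if it is $b^4$-clear among the carriers and stays $b^2/2$ away from the translates of $z_0$. A function $L=\sum\lambda_e|e|$, with $\lambda_e\ge0$, \emph{represents} $(F_j)$ if $\nabla_jL=F_j$ at the given configuration.

\begin{lemma}\label{L:edges}
Every family satisfying \eqref{force} is represented using good edges, with $L$ taking any prescribed value larger than $C\delta$. Any two carriers are joined by a chain of at most $N^C$ good edges.
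\end{lemma}

\begin{proof}
\emph{Small forces.} Call an edge \emph{free} if it stays $b^2$ away from the translates of $z_0$. Each carrier is at distance at least $b/2$ from $z_0$. So the far endpoints of the edges from a given carrier that are not free lie in $O(1)$ strips of width $Cb$. By \eqref{LLN}, these strips contain at most $\Lambda^CN^{17/18}$ carriers.

For points $z,z'$ of the torus, lifted so that $|z-z'|\le1$, call the segments from $z$ to $z'\pm100$ and $z'\pm100i$ their \emph{four edges}. The directions of these edges are close to $\pm1,\pm i$. They therefore represent any pair of opposite forces $\pm f$ at $z,z'$, with $L\le C|f|$. Given two carriers, there is a third whose four edges to both are free. It follows that any family with $\sum F_j=0$ is represented by free edges, with $L\le C\sum|F_j|$.

\emph{The stress.} Let $\chi\ge0$ be smooth and supported in $(\frac12,1)$, with $\frac12\int_{\R^2}\chi(|e|)|e|\,de=1$. With $\hat e=e/|e|$, put
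\[
\phi(x,e)=r^{-3}\chi(|e|/r)\;\hat e\cdot\tilde R(x+e/2)\hat e .
\]
The average of $(\hat e\cdot\tilde R\hat e)\,\hat e\otimes\hat e$ over the circle is $R$. Taylor expansion gives
\[
-\int\phi(x,e)\hat e\,de=F(x)+O(\Lambda^Cr),\qquad\tfrac12\int\phi(x,e)|e|\,de=\tr R(x)+O(\Lambda^Cr).
\]
For $j<k\le N$, give the short edge from $z_j$ to $z_k$ the weight $\Gamma^2\phi(z_j,z_k-z_j)/(\rho(z_j)\rho(z_k))$. This weight is symmetric in $j,k$. Discard the edges that are not free. By \eqref{LLN} and the count above, the result has $L\le C\delta$ and represents $(F_j)$ up to a family with sum zero and total size $\Lambda^Cr$. The previous paragraph handles that remainder.

\emph{Clearance.} If another carrier lies within $b^4$ of an edge, replace the edge by the two segments through that carrier, and repeat. The carriers are $b$-separated, and each split adds at most $2b^4$ to the total length. So an edge $e$ is split at most $2|e|/b$ times. The resulting chain stays within $Cb^3$ of $e$ and has length at most $2|e|$. The gradient of its length differs from $\nabla|e|$ by at most $Cb^2|e|$. Thus free edges can be replaced by chains of good ones. This leaves an error with sum zero that free edges represent with less than half of the previous value of $L$. Iterating removes the error.

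Finally, take a good edge $e$ and represent $-\nabla|e|$ by good edges. Adding $|e|$ gives $L_0>0$ with $\nabla L_0=0$. A multiple of $L_0$ raises $L$ to the prescribed value.
\end{proof}

\subsection{The mirrors}

Errors in the carriers' positions grow at a rate up to $N^C$, so they must be corrected repeatedly. We provide fresh parameters for each correction.

Divide $[0,T]$ into windows of length about $\Delta$, starting at times $T_k$. For each window $k$ and each carrier $j$, introduce two vortices $y_{kj},y'_{kj}$ of circulation $g$, called \emph{mirrors}. Let $n_*$ be their total number. We may assume $n_*\varsigma\le1$.

First let the mirrors be trajectories of $U$, started at independent uniform points of $B(z_0(0),\varsigma)$. By \eqref{quiet},
\begin{equation}\label{rot}
\nabla U=-i\Omega+O(N^C\varsigma)\qquad\text{on }B(z_0,10\varsigma).
\end{equation}
So their flow preserves area and changes distances by at most a factor two. We can choose the starting points so that the mirrors are always $10\sigma$-separated, and so that the four edges from $z_j$ to $y_{kj}$ are $10\sigma$-clear at time $T_k$. Indeed, each possible obstruction confines one mirror, given the others, to a strip of width $N^C\sigma$. This has probability at most $N^C\sigma/\varsigma$, and there are at most $N^Cn_*^2$ obstructions.

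Next translate all carriers by $-g\sum_ay_a/\sum_j\Gamma_j$, where $a$ runs over the mirrors. Let the mirrors solve $\dot y_a=X_a$, in the field of all the slow vortices, from the same starting points. By \eqref{rot} and Gronwall's inequality, this changes the paths by $O(N^Cn_*g/\sigma)$, which is much less than $\varrho$. Call the resulting configuration $Z^*(t)$, and let $H_0=H(Z^*(0))$. It is $\sigma$-separated and has constant momentum. Good edges are $\sigma$-clear in it. The required forces on the carriers still satisfy \eqref{force}, and $|H(Z^*)-H_0|\le\gamma^2$ by \eqref{Hconst}.

For $T_k\le t<T_k+\varrho$, which we call the $k$th \emph{correction phase}, the four edges from $z_j^*$ to $y_{kj}^*$ are $\sigma$-clear. Let $\hat e_n$ be their directions, and put
\[
\lambda_n=1-\hat e_n\cdot\Big(\sum\hat e_{n'}\otimes\hat e_{n'}\Big)^{-1}\sum\hat e_{n'},\qquad B_{kj}=\sum_n\lambda_n\frac{\hat e_n^\perp\otimes\hat e_n^\perp}{|e_n|}.
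\]
Then $\frac12\le\lambda_n\le2$, $\sum\lambda_n\hat e_n=0$, and $B_{kj}$ is comparable to $\Id$. During the phase, give these edges the weights $g\Gamma_j\lambda_n/\varrho$. They exert no net force at $Z^*$. Together with Lemma~\ref{L:edges}, we obtain for each $t$ a nonnegative combination $L_t=\sum\lambda_e(t)|e|$ of $\sigma$-clear edges such that
\begin{equation}\label{ref}
L_t(Z^*)=\frac{\gamma^2}{2\pi},\qquad\dot z^*_a=X_a(Z^*)+i\Gamma_a^{-1}\nabla_aL_t(Z^*)\quad\text{for all slow vortices.}
\end{equation}
The part of $L_t$ that involves only carriers has first and second derivatives bounded by $N^C$.

\subsection{The itinerary}

Let $\tau=d^{1/2}$. We prescribe a walk on the edges, divided into cycles that start and end at $z_1$. In cycle $l$ put $t=l\tau$. For each edge with $\lambda_e(t)>0$, the walk goes along good edges to a carrier at one end of $e$. It then traverses $e$ exactly $2\lfloor\lambda_e(t)\tau/(2\pp(Z^*(t)))\rfloor$ times, and returns to $z_1$. The whole walk has $O_*(1/d)$ steps.

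The parameters are $s\in[-10,10]$ and $\mu=(\mu_{kj})$ with $|\mu_{kj}|\le\varrho$. Initially the carriers are at their positions in $Z^*(0)$. The mirror $y_{kj}$ is displaced by $\mu_{kj}$, and $y'_{kj}$ by $-\mu_{kj}$. The pair arrives at $z_1$ with $\vartheta=0$, $\zeta=s-iY$ and $2\gamma|D|=\pp(Z)$.

Let $\mathcal G_0$ be the whole parameter set. Given $\mathcal G_n$, take its compact subset on which \eqref{tol} holds with $Z^*=Z^*(l\tau)$, where $l$ is the current cycle. Apply Lemma~\ref{L:bounce} to this subset and the next edge of the walk. This defines $\mathcal G_{n+1}$.

For a parameter that completes cycle $l$, let $Z_l$ be $\hat Z$ at its start. Summing \eqref{step} over the cycle gives
\begin{equation}\label{cycle}
Z_{l+1}=Z_l+\tau\mathcal V_l(Z_l)+O_*(\tau^2),\qquad\mathcal V_{l,a}(Z)=\frac{\pp(Z)}{\pp(Z^*(l\tau))}\Big(\frac{2\pi L_{l\tau}}{\gamma^2}X_a+\frac i{\Gamma_a}\nabla_aL_{l\tau}\Big)(Z).
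\end{equation}
The connecting chains and the rounding contribute $O_*(d)=O_*(\tau^2)$. By \eqref{ref}, $\mathcal V_l(Z^*(l\tau))=\dot Z^*(l\tau)$. Write $Z_l-Z^*(l\tau)=(\delta z,\delta y)(l\tau)$. We will impose the feedback rule
\begin{equation}\label{feed}
\mu_{kj}=\Pi\Big(e^{i\Omega T_k}g^{-1}\big(iB_{kj}(T_k)\big)^{-1}\delta z_j(T_k)\Big),
\end{equation}
where $\Pi$ is the projection onto the disc of radius $\varrho$. Put $\eta=c_0g\varrho$, with $c_0$ so small that $\Pi$ is inactive when $|\delta z_j|\le2\eta$.

\begin{lemma}\label{L:feed}
Suppose that a parameter lies in $\mathcal G_n$ and satisfies \eqref{feed} for all windows begun so far. Then $|\delta z|_\infty\le2\eta$ and $|\delta y|_\infty\le2\varrho$ at the start of each cycle so far. Cycle $l$ starts at time $l\tau+O(N^C\eta)$. In particular \eqref{tol} holds at step $n$.
\end{lemma}

\begin{proof}
We argue by induction on the cycle. We have $\sum_a\Gamma_a\mathcal V_{l,a}=0$, the momentum of $Z^*$ is constant, and the initial displacements sum to zero. Hence $|g\sum_a\delta y_a|\le N^C\eta$. The mirrors lie in a disc of radius $C\varsigma$. For any $f\in C^2$ on that disc, Taylor expansion gives
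\[
\Big|g\sum_a\big(f(y_a)-f(y_a^*)\big)\Big|\le C\|f\|_{C^2}\big(N^C\eta+n_*g\varsigma\varrho\big)\le N^C\|f\|_{C^2}\,\eta .
\]
The interactions among the mirrors change $H$ by $O(n_*^2g^2\varrho/\sigma)=o(\eta)$. So $H$, and $X_j$ for each carrier $j$, differ from their values at $Z^*$ by $O(N^C\eta)$. The same holds for $L_{l\tau}$, because its mirror terms are critical at $Z^*$. Thus the scalar factors in \eqref{cycle} are $1+O(N^C\eta)$, and each cycle lasts $\tau(1+O(N^C\eta))$.

For a mirror, \eqref{rot} gives
\[
\mathcal V_{l,a}(Z_l)-\dot y_a^*=-i\Omega\,\delta y_a+o(\varrho).
\]
In its own correction phase there is an additional term $O(\Gamma_j)$, whose total effect is $O(\Gamma_j\varrho)=o(\varrho)$. Hence $\delta y_a(t)=e^{-i\Omega t}\delta y_a(0)+o(\varrho)$.

For a carrier, $\mathcal V_{l,j}(Z_l)-\dot z_j^*=O(N^C\eta)$ outside the correction phases. In phase $k$ there is the additional term
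\[
-\frac g\varrho\,iB_{kj}(T_k)\,\delta y_{kj}=-\frac{\delta z_j(T_k)+o(\eta)}\varrho ,
\]
where we used \eqref{feed}. The phase has length $\varrho$, and $N^C\Delta=o(1)$. So $|\delta z_j|\le|\delta z_j(T_k)|+o(\eta)$ throughout the window, and $\delta z_j(T_{k+1})=o(\eta)$. This closes the induction. Within a cycle, $\hat Z$ moves by only $O_*(\tau)$.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}}

The right-hand side of \eqref{feed} is continuous on the compact set of parameters that reach window $k$. Extend it by Tietze's theorem to all of $\mathcal G_0$, with values in the same disc. This defines a continuous map $\mathcal F(s,\mu)$ into the set of possible $\mu$.

We use Browder's theorem \cite{Br}. If $Q\subset\R^n$ is compact and convex and $\mathcal F\colon[s_0,s_1]\times Q\to Q$ is continuous, then $\{\mu=\mathcal F(s,\mu)\}$ contains a continuum meeting both $s=s_0$ and $s=s_1$.

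We obtain a continuum $\mathcal C_0$ on which $\zeta_1=s$ takes both values $\pm10$, and on which \eqref{feed} holds for every window that is reached. Lemmas~\ref{L:feed} and \ref{L:bounce} now give continua $\mathcal C_{n+1}\subset\mathcal C_n\cap\mathcal G_{n+1}$ until the walk ends. Choose a parameter in the last one, and let $v^\nu$ be the corresponding solution.

Let $\omega_1$ be the periodization of $\Gamma\sum_{j\le N}f_j$, and let $\omega_2$ be the contribution of the other vortices. Up to time $T-\Lambda^{-1}$, the carriers stay within $1/N$ of the paths in \eqref{LLN}. The pair contributes $O(\gamma d)\|f\|_{\Lip}$ to $\int f\omega_2$, and the remaining vortices have total circulation $4\Gamma'+n_*g$. With Lemma~\ref{L:conf} this gives \eqref{weak}. The other bounds on $\omega_1,\omega_2$ are immediate. Splitting $K$ at distance $\Lambda^{-4}$ gives the second bound in \eqref{close}.

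Finally, by \eqref{Hconst} and the formula for the energy of small discs,
\[
\|v^\nu(t)\|_2^2\le\|v^\nu(0)\|_2^2\le\|V(0)\|_2^2+C\big(\delta+N\Gamma^2\big)\log(1/\eps)\le\|V(t)\|_2^2+C\delta\log\Lambda .
\]
Since $|\int(v^\nu-V)\cdot V|\le\Lambda^{-1}$, the first bound in \eqref{close} follows. We take $\eps$ to be an exact power of $\Lambda$, so that $\nu=\eps^5$ is one too. \qed

\section{The vertical velocity}\label{s:scalar}

We prove Proposition~\ref{P2}. Constants may now depend on $(v,\theta)$. After an affine change, $\theta$ takes values in $[0,1]$. Put $U=\ell^{\alpha/2}$ and $n\approx\ell^{-\alpha/8}$, and choose
\[
\ell\gg\tau\gg h_1\gg\epsilon\gg\tau'\gg A\gg h_2\gg\eta\gg h\gg\Lambda^{-1}.
\]
These letters are unrelated to those of Section~\ref{s:horizontal}. A subscript $\ell$ denotes mollification in space and time. The field $\bar v=v_\ell$ solves \eqref{ER} with stress $O(\ell^{2\alpha})$.

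\subsection{Colors}

The \emph{colors} are the values $\xi_j=j/n$, $0\le j\le n$. Let $\mathsf h_j$ be the piecewise linear function equal to one at $\xi_j$ and to zero at the other multiples of $1/n$. By \eqref{entropy},
\[
\mathsf m_j=-n\big(\partial_t(\theta-\xi_j)_++\dv(v(\theta-\xi_j)_+)\big)\ge0,
\]
and $\mathsf m_j=0$ unless $0<j<n$. Define
\[
f_j=(1-\tfrac1n)\,\mathsf h_j(\theta)_\ell+\tfrac1{n(n+1)},\qquad m_j=(1-\tfrac1n)(\mathsf m_j)_\ell,\qquad J_j=(1-\tfrac1n)\big((v\mathsf h_j(\theta))_\ell-\bar v\,\mathsf h_j(\theta)_\ell\big).
\]
The function $\mathsf h_j$ is $n$ times the second difference in $j$ of $(\cdot-\xi_j)_+$. Therefore
\begin{equation}\label{kin}
\partial_tf_j+\dv(\bar vf_j+J_j)=2m_j-m_{j-1}-m_{j+1}.
\end{equation}
We have $\sum f_j=1$, $\sum J_j=0$, $f_j\ge c\ell^{\alpha/4}$ and $|J_j|\le C\ell^\alpha$. The first few derivatives of all these functions are bounded by $\ell^{-C}$. Equation \eqref{kin} describes colors that drift relative to $\bar v$, while equal amounts of $\xi_{j-1}$ and $\xi_{j+1}$ mix to form $\xi_j$.

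Let $t_k=\ell+k\tau$ and $F_j=\sum_{j'<j}f_{j'}$, and let $\{\cdot\}$ denote the fractional part. Define a striped function by
\[
c_k(x)=\xi_j\qquad\text{if }\{x_1/h_1\}\in[F_j,F_j+f_j)(t_k,x).
\]
Then $\|c_k-\theta(t_k)\|_1\le C/n$. Let $E_k$ be the set where $\{x_1/h_1\}\in[F_j,F_j+2\tau m_j)(t_k,x)$ for some $j$. With $\mathrm{sq}$ the $1$-periodic square wave of values $\pm1$, put
\[
c_k'=c_k+\tfrac1n\mathbf 1_{E_k}\,\mathrm{sq}(x_1/A).
\]
In $c_k'$ the color $\xi_j$ has local density $f_j-\tau(2m_j-m_{j-1}-m_{j+1})$. The functions $c_k$ and $\mathbf 1_{E_k}$ have total variation at most $Cn/h_1$.

In each step $[t_k,t_{k+1}]$ we first rearrange $c_k$ into $c'_{k+1}$. In the last $\tau'$ units of time we let viscosity erase the fine stripes. On each of these two intervals we set
\[
V=\bar v+\nabla^\perp\big(\psi(t,\Phi)\big),
\]
where $\Phi$ denotes the labels of $\bar v$ based at the left endpoint, and $\psi$ vanishes near both endpoints.

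\subsection{The stirring field}

\emph{Rearranging.} Let $\mathcal X$ be the flow map of $\bar v$ over the first interval. Divide $\T^2$ into an even grid of cells of side $h_0\approx U\tau$, and divide the cells into squares of side $h_2$. After changing a fraction $\tau^2$ of each cell, both $c_k$ and $c'_{k+1}\circ\mathcal X$ are constant on squares.

Integrate \eqref{kin} over the image of a cell $Q$ under the flow of $\bar v$. We find that the area of color $\xi_j$ in $Q$ for $c'_{k+1}\circ\mathcal X$, minus that for $c_k$, is
\[
-\tau\int_{\partial Q}J_j(t_k)\cdot\mathbf n+O(\ell^{-C}\tau^2)|Q| .
\]
The fluxes through each side sum to zero over $j$. Each is $O(\ell^{\alpha/2})|Q|$, which is much smaller than the area of any color in $Q$. We can therefore exchange these amounts between adjacent cells, rounded to whole squares. This takes four permutations of squares, each acting within disjoint pairs of cells. A fifth permutation, within cells, then matches $c'_{k+1}\circ\mathcal X$ outside a set of measure $\ell^{-C}\tau^2$.

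A permutation of a rectangular grid with sides at most $k'$ is a product of $O(k')$ rounds of disjoint transpositions of neighbors \cite{ACG}. So we need $O(h_0/h_2)$ rounds, and may give each a time $\asymp h_2/U$.

To transpose two squares, center their union at the origin. If it is horizontal, put $|y|_*=((y_1/h_2)^p+(2y_2/h_2)^p)^{1/p}$, with $p\approx1/\eta$ even, and otherwise exchange the coordinates. Use a stream function $\chi(|y|_*^2)$, where $\chi$ is constant near $0$, vanishes on $[1,\infty)$, and is affine with slope $-1$ on $[\eta,1-\eta]$. In the affine range all orbits have the same period, by homogeneity, and half a period maps $y$ to $-y$. After multiplying by a suitable bump function of time, we obtain the transposition outside a fraction $O(\eta)$ of the two squares. In action-angle variables the flow is a twist, so its Lipschitz constant is at most $\eta^{-C}$.

\emph{Erasing.} Let $\mathsf s$ be smooth and $1$-periodic, with mean zero, $|\mathsf s|\le1$, $\mathsf s'\le1$, and $\mathsf s(y)=y-\frac12$ on $[\epsilon^2,1-\epsilon^2]$. Put $M_0=U\epsilon^{10}/h$. We use the shears
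\[
\dot y=M_0h\,q(t)\,\mathsf s(y_2/h)\,e_1\qquad\text{and}\qquad\dot y=-M_0h\,q(t)\,\mathsf s(y_1/h)\,e_2 .
\]
Here $0\le q\le1$. Each shear is switched on and off in time $\epsilon^{10}/M_0$, and $q=1$ in between.

First apply one horizontal shear with total displacement $K_1A\,\mathsf s(y_2/h)$, where $K_1\approx\epsilon^{-5}$ is an integer. Then apply a \emph{burst} of $n_b$ pairs, each consisting of a horizontal and a vertical shear with $M_0\int q\,dt=3$. The linear part of one pair is
\[
\mathsf P=\begin{pmatrix}1&3\\-3&-8\end{pmatrix},
\]
which is hyperbolic. Let $\varkappa>1$ be its spectral radius. With $\nu=\Lambda^{-C_*}$, choose $n_b=O(\log\Lambda)$ so that
\begin{equation}\label{nb}
(\nu/M_0)^{1/2}\varkappa^{n_b}\asymp\epsilon^4h .
\end{equation}
All these shears fit in the time $\tau'$.

\emph{The hypotheses of Proposition~\ref{P1}.} In both constructions $|\nabla\psi|\le CU$, $|\partial_t\psi|\le CU^2$ and $|\psi|\le Ch_2$. By \eqref{stir}, the stress of $V$ has $L^1$ norm $O(U^2)$. Also $\|V-v\|_\infty\le CU$, so $\osc\|V\|_2^2\le CU$. The $C^6$ norms of $V$ and $R$ are bounded by a power of $1/h$, independently of $n_b$.

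Set $M=(1+\epsilon^{10})M_0$. While rearranging, $|\curl V|$ is much smaller than $M_0$. While erasing, $|\nabla\Phi-\Id|\le\tau'\ell^{-C}$, and $\curl V=-M_0q\,\mathsf s'|\nabla\Phi_j|^2+o(\epsilon^{10}M_0)$, where $\Phi_j$ is the label on which the shear depends. Hence $\rho\ge\frac12\epsilon^{10}M_0$ everywhere, and
\begin{equation}\label{empty}
\rho\le2\epsilon^{10}M_0\qquad\text{where $q=1$ and $\mathsf s$ is affine.}
\end{equation}
Proposition~\ref{P1} applies. By \eqref{empty}, few carriers lie in the regions where the flow is a linear shear. This is what lets us control the gradient of $v^\nu$ there.

\subsection{Transport and dissipation}

Let $S$ denote the solution operator of \eqref{AD}, with velocity $v^\nu$, over a given time interval. It contracts every $L^p$ norm. We have $S\phi(x)=\mathbb E\,\phi(X)$, where $X$ is the backward stochastic trajectory from $x$. If $x$ is uniformly distributed, then so is $X$ at each time.

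Suppose that on some interval the flow maps of $V$ have Lipschitz constant at most $\Lambda^{1/10}$, and let $\mathcal X_V$ be the final one. If $|\phi|\le2$ and $\|\phi\|_{BV}\le\Lambda^{1/10}$, then
\begin{equation}\label{comp}
\|S\phi-\phi\circ\mathcal X_V^{-1}\|_1\le C\Lambda^{-1/10}.
\end{equation}
To see this, mollify $\phi$ at scale $\Lambda^{-1/5}$. Its transport by $V$ then has gradient $O(\Lambda^{3/10})$. The $L^2$ energy estimate and \eqref{close} bound the squared difference of the two evolutions by $C(\Lambda^{-2}\Lambda^{3/10}+\nu\Lambda^{3/5})$.

Apply \eqref{comp} to each round of transpositions, replacing the result each time by the exactly permuted function. This costs $O(\eta)$ per round. Over the rearranging interval we obtain
\begin{equation}\label{rearr}
\|Sc_k-c'_{k+1}\|_1\le\ell^{-C}\tau^2 .
\end{equation}

\begin{lemma}\label{L:erase}
Over the erasing interval, $\|Sc'_{k+1}-c_{k+1}\|_1\le\tau^2$.
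\end{lemma}

\begin{proof}
Write $\mathbf e(x)=e^{2\pi ix}$, and drop the index $k+1$. Estimate \eqref{comp} applies to the first shear. It moves labels by at most $K_1A$, which changes $c$ and $\mathbf 1_E$ by less than $\epsilon$ in $L^1$. Truncate the Fourier series of $\mathrm{sq}$, and use that $\mathsf s(y)=\{y\}-\frac12$ outside a set of measure $2\epsilon^2$. Up to $C\epsilon$ in $L^1$, the function at the start of the burst is
\[
c(\Phi)+\tfrac1n\mathbf 1_E(\Phi)\sum_{0<|j|\le\epsilon^{-2}}\mathsf c_j\,\mathbf e(j\Phi_1/A)\,\phi_j,\qquad\phi_j=\mathbf e(-jK_1\Phi_2/h),\quad|\mathsf c_j|\le1/|j| .
\]
During the burst, the label of a stochastic trajectory moves by $O(h\log\Lambda)$ in the mean, by \eqref{close}. Mollify the factors other than $\phi_j$ at scale $h^{1/2}$. We see that they may be taken outside $S$ with an error $O(\epsilon)$. At the end, $\|c(\Phi)-c\|_1\le\epsilon$. It therefore suffices to prove that $\|S\phi_j\|_2^2\le C\epsilon$ over the burst.

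Let $X,X'$ be backward trajectories from the same uniformly distributed point, driven by independent Brownian motions, and let $Z=X-X'$. Then
\begin{equation}\label{fd}
\|S\phi_j\|_2^2=\mathbb E\big[\phi_j(X)\overline{\phi_j(X')}\big],
\end{equation}
with $X,X'$ evaluated at the start of the burst. We show that $Z$ is nearly Gaussian.

During a given shear, call a point \emph{regular} if the label on which the shear depends is at least $5\epsilon^2h$ from $h\Z$. That label is constant along trajectories of $V$. By \eqref{close}, its variation along $X$ has mean at most $C(\Lambda^{-2}+\nu^{1/2})$. So $X$ is regular throughout the burst, except with probability $C\epsilon^2\log\Lambda$.

Let $B(t)$ be $M_0q\,e_1\otimes e_2$ or $-M_0q\,e_2\otimes e_1$, according to the shear. We claim that for regular $x$ and $|x-x'|\le\epsilon^2h$,
\begin{equation}\label{lusin}
|v^\nu(x)-v^\nu(x')-B(x-x')|\le\big(\mathcal M(x)+\mathcal M(x')\big)|x-x'|,\qquad\int\|\mathcal M\|_1\,dt\le C\epsilon^{10}\log^3\Lambda .
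\end{equation}
With $V$ in place of $v^\nu$, the first inequality holds for $\mathcal M=C\epsilon^{10}M_0$. Write $v^\nu-V=K*\omega$, with $\omega=\omega_1+\omega_2-\rho$. Let $\chi$ be a smooth cutoff at scale $\epsilon^2h$. We take it supported where $\mathsf s$ is affine, and equal to one within $2\epsilon^2h$ of the regular set.

By \eqref{weak}, the gradient of $K*((1-\chi)\omega)$ is at most one within $\epsilon^2h$ of the regular set. By \eqref{weak} and \eqref{empty}, $\|\chi\omega\|_1\le C\epsilon^{10}M_0$ when $q=1$. During the switching times $\|\chi\omega\|_1\le CM_0$. Let $p=1+1/\log\Lambda$. Since $|\omega|\le\Lambda^C$, the same bounds hold for $\|\chi\omega\|_p$. The Calder\'on--Zygmund and Hardy--Littlewood operators both have norm $O(\log\Lambda)$ on $L^p$. Difference quotients are bounded by the maximal function of the gradient at the two endpoints. Adding the maximal function of $C|\nabla K*(\chi\omega)|$ to $\mathcal M$ proves \eqref{lusin}.

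Let $Z^0$ solve the backward linear equation with drift $B$, driven by the same noise as $Z$, and starting from zero. Its propagator over $n'$ pairs has norm at most $C\varkappa^{n'}$. Give each time the weight $\varkappa^{n'}$, where $n'$ is the number of pairs that remain to be traversed. By \eqref{nb}, the weighted supremum of $|Z^0|$ has mean $O(\epsilon^4h)$. So it is at most $\epsilon^3h$, except with probability $C\epsilon$. By \eqref{lusin}, $I=\int(\mathcal M(X)+\mathcal M(X'))\,dt$ is at most $\epsilon^8$, except with probability $\epsilon$.

Outside these exceptional events, Gronwall's inequality in the weighted norm gives $|Z-Z^0|\le CI\epsilon^3h\le C\epsilon^{11}h$. In particular $|Z|$ never reaches $\epsilon^2h$, so \eqref{lusin} applies throughout. Since $|j|K_1\le C\epsilon^{-7}$ and $|\nabla\Phi-\Id|\le\epsilon^{10}$, the quantity in \eqref{fd} equals
\[
\mathbb E\,\mathbf e(-jK_1Z^0_2/h)+O(\epsilon).
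\]
The variable $Z_2^0$ is a centered Gaussian. Its standard deviation is at least $c\epsilon^4h$, by \eqref{nb} and because no eigenvector of $\mathsf P$ is horizontal. So the last expectation is at most $\exp(-c\epsilon^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
Take $\theta^\nu(t_0)=c_0$. By \eqref{rearr}, Lemma~\ref{L:erase} and contraction in $L^1$,
\[
\|\theta^\nu(t_k)-\theta(t_k)\|_1\le\ell^{-C}\tau+C/n\le C\ell^{\alpha/8}.
\]
Within a step, stochastic trajectories move by $O(\tau)$ in the mean. So $S$ changes the H\"older function $\theta(t_k)$ by $O(\tau^\alpha)$ in $L^1$. This gives the estimate at intermediate times.
\end{proof}

\section{A dissipative solution}\label{s:example}

We prove Theorem~\ref{T2}. By Theorem~\ref{T1} and the energy equality for $u^\nu$, it suffices to construct $u$. We build a cascade for the vertical velocity out of shears. We then correct the horizontal velocity by perturbations whose flows return to the identity, so that they do not disturb the cascade.

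To avoid losing derivatives, say that a function has \emph{size} $\Lambda$ if $\|\partial^k_{t,x}f\|_\infty\le\Lambda^{|k|+1}|k|!^2$ for all $k$. All cutoffs are taken in this Gevrey class. Up to replacing $\Lambda$ by $\Lambda^C$, the class is preserved by products, compositions, $\mathcal R$, the Leray projector $\mathbb P$, and square roots of functions bounded below by $\Lambda^{-1}$. It is also preserved by taking flows and inverse maps with bounded gradient. We use the Schauder bound $\|\mathcal R\dv F\|_\infty\le C\|F\|_\infty^{9/10}\|F\|_{C^1}^{1/10}$.

\subsection{The horizontal perturbations}

\begin{lemma}\label{L:nash}
Let $(V,R)$ solve \eqref{ER} and have size $\Lambda$. Let $\Lambda^{-1}\le\delta\le1$, and let $\lambda=\mu^2\ge\Lambda^C$ with $\mu\in\mathbb N$. In each case below there is a solution $(V',R')$ of size $\lambda^C$ with $\|V'-V\|_\infty\le C\delta^{1/2}$ and the stated properties.
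\begin{enumerate}
\item[(a)] Suppose $\|R\|_\infty\le C\delta$. Then $\|R'\|_\infty\le\lambda^{-1/4}$, and the energy changes by $O(\delta)$. There are area-preserving diffeomorphisms $\mathcal P(t)$ carrying trajectories of $V$ to trajectories of $V'$, with $|\mathcal P-\Id|\le\lambda^{-1/4}$ and $|\nabla\mathcal P|\le\lambda^2$. At the \emph{rest times} $\{\mu t\}\le\frac12$, they agree with maps $\mathcal P_0$ of size $\lambda^C$ satisfying $|\nabla\mathcal P_0-\Id|\le\lambda^{-1/4}$.
\item[(b)] Suppose $\osc\|V\|_2^2\le C\delta$. Then $V'=V$ on $\{|x_2|\le\frac14\}$, $\|R'\|_\infty\le\|R\|_\infty+\lambda^{-1/4}$, and $\osc\|V'\|_2^2\le\lambda^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{pulse} is a perturbation with stream function $(\sqrt2\pi\lambda)^{-1}a\sin(2\pi\lambda k\cdot\Phi)$. Here $k\in\Z^2\setminus\{0\}$ is bounded, $a$ is supported in a time interval of length $O(1/\mu)$, and $\Phi$ denotes labels based in that interval. We assume that the first few spatial derivatives of $a$ and of $D_ta/\mu$ are $O(\Lambda^C)$. With $\mathsf k=\nabla^\perp(k\cdot\Phi)=k^\perp+O(\Lambda^C/\mu)$,
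\[
w\otimes w=a^2\,\mathsf k\otimes\mathsf k\,\big(1+\cos(4\pi\lambda k\cdot\Phi)\big)+O(\Lambda^C/\lambda).
\]
Since $\mathsf k\cdot\nabla(k\cdot\Phi)=0$, the divergence of the oscillating part has amplitude $O(\Lambda^C)$. One integration by parts shows that its image under $\mathcal R$ is $O(\Lambda^C\lambda^{-9/10})$. By \eqref{stir}, a pulse therefore changes the stress by $-a^2k^\perp\otimes k^\perp+O(\lambda^{-1/3})$. It changes $\|V\|_2^2$ by $|k|^2\int a^2+O(\lambda^{-1/3})$.

(a) For $k\in\{e_1,e_2,e_1+e_2,e_1-e_2\}$, write
\[
R+C'\delta\,\Id=\sum_kR_k,\qquad R_k=a_k^2\,k^\perp\otimes k^\perp,\qquad a_k\asymp\delta^{1/2},
\]
with $a_k^2$ affine in $R$ and $C'$ large. Choose $1$-periodic functions $g_k$ with disjoint supports in $(\frac12,1)+\Z$, with $\int_0^1g_k=0$ and $\int_0^1g_k^2=1$. Let $H_k$ be periodic with $H_k''=g_k^2-1$. Let $\mathcal P_0(t)$ be the time-one map of the divergence-free field
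\[
\xi=-\mu^{-2}\sum_kH_k(\mu t)\,\mathbb P\dv R_k .
\]
The images under $\mathcal P_0$ of the trajectories of $V$ have velocity $V_1=(\partial_t\mathcal P_0+V\cdot\nabla\mathcal P_0)\circ\mathcal P_0^{-1}$. We have $V_1-V=O(\Lambda^C/\mu)$ and $\partial_t(V_1-V)=\partial_t^2\xi+O(\Lambda^C/\mu)$, with the same bounds for the first few spatial derivatives. So $V_1$ has stress $\sum_kg_k^2(\mu t)R_k+O(\Lambda^C/\mu)$.

On each period $[t_0,t_0+1/\mu]$, add to $V_1$ the pulses with $a=g_k(\mu t)\,a_k(t_0,\Phi)$, where $\Phi$ denotes the labels of $V_1$ based at $t_0$. They have disjoint supports in time and cancel this stress up to $\lambda^{-1/4}$. In labels, each pulse is an autonomous flow run with the time factor $g_k$. It therefore returns to the identity. In the coordinates $(k^\perp\cdot y,\lambda k\cdot y)$ its vector field has gradient $O(\Lambda^C)$, so its flow has Lipschitz constant $O(\lambda)$. Conjugate this flow by $\Phi$ and compose with $\mathcal P_0$ to obtain $\mathcal P$.

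(b) Let $E(t)=\sup_{t'}\|V(t')\|_2^2+\delta-\|V(t)\|_2^2$. Take bump functions $b_0(x_2),b_1(x_2)$ of unit $L^2$ norm, with disjoint supports in $\{|x_2|>\frac14\}$. Take a partition $\sum_l\chi_l^2(\mu t)=1$ by integer translates, in which only consecutive terms overlap. Add the pulses with $k=e_2$ and $a=E^{1/2}\chi_l\,b_{l\bmod2}$. They have disjoint supports. Their stresses $a^2e_1\otimes e_1$ are divergence free and may be omitted. They add $E+O(\lambda^{-1/3})$ to the energy.
\end{proof}

\subsection{Inductive estimates}

Let $\mathcal A_A$ denote averaging over translations by $[-A/2,A/2]^2$. Fix a smooth function $\Theta_{\rm in}\not\equiv0$, with mean zero and support in $\{|y_2|\le\frac1{40}\}$. Fix a cutoff $\chi(y_2)$ that equals one for $|y_2|\le\frac1{10}$ and zero for $|y_2|\ge\frac18$.

A \emph{program} consists of a velocity $W_q(t,y)$, which at each time is a horizontal or vertical shear, and finitely many times $t_a$ at which $\mathcal A_{A_q}$ is applied. Each $t_a$ is the first point of a \emph{slot} $S_a$, which is a finite union of intervals. The convex hulls $I_a$ of the slots have disjoint interiors, and $W_q=0$ on them. Let $\Theta_q$ be the evolution of $\Theta_{\rm in}$ under the program. Let $\tilde W_q$ be obtained from $W_q$ by multiplying its stream function by $\chi$.

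With $\delta_q=\Lambda_q^{-c}$ for a small absolute $c>0$, we construct a program, a solution $(v_q,R_q)$ of \eqref{ER}, and area-preserving diffeomorphisms $\Phi_q(t)$, such that:
\begin{enumerate}
\item $(v_q,R_q)$ has size $\Lambda_q$, $\|R_q\|_\infty\le\delta_q$, and $\osc\|v_q\|_2^2\le\delta_q$.
\item $(\partial_t+v_q\cdot\nabla)\Phi_q=\tilde W_q(t,\Phi_q)$ wherever $|\Phi_{q,2}|\le\frac16$, and $|\nabla\Phi_q|\le\Lambda_q$. On the slots, $\Phi_q$ agrees with a map of size $\Lambda_q$. Both $|\Phi_q-\Id|$ and, on the slots, $|\nabla\Phi_q-\Id|$ are at most $\sum_{q'<q}\delta_{q'}$.
\item The slots consist of at most $\Lambda_q$ intervals in all, and $\Lambda_q^{-1}\le A_q\le\delta_q|S_a|$. The flow maps of $W_q$ on intervals that contain no averaging time have Lipschitz constant at most $\Lambda_q$.
\item $|\Theta_q(t_a^-,y)-\Theta_q(t_a^-,y')|\le\delta_q$ whenever $|y-y'|\le A_q$.
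\end{enumerate}
An average $\mathcal A_{A_q}$ of a bounded function is $C/A_q$-Lipschitz. So by 3, $\Theta_q$ is $C\Lambda_q^2$-Lipschitz at all times.

We start with $v_0=W_0=0$, $R_0=0$, $\Phi_0=\Id$, a single slot $[0,1]$, and $A_0=\Lambda_0^{-1}$, where $\Lambda_0$ is large.

\subsection{The inductive step}

Drop the index $q$ from $\Lambda,\delta,A$. Let $\lambda$ be a large fixed power of $\Lambda$, and put $N=\lambda^{1/2}$ and $A_{q+1}=\lambda^{-9/8}$. Let $\mathsf s$ be a smoothing at scale $\lambda^{-1/4}$ of the $1$-periodic triangle wave with range $[-\frac12,\frac12]$.

Divide each slot into four consecutive parts of equal measure. Replace its averaging by the following four operations, one in each part:
\begin{enumerate}
\item[] a horizontal shear with displacement $A\,\mathsf s(\lambda y_2)$;
\item[] $N$ applications of $\mathcal A_{A_{q+1}}$;
\item[] a vertical shear with displacement $A\,\mathsf s(\lambda y_1)$;
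\item[] $N$ further applications of $\mathcal A_{A_{q+1}}$.
\end{enumerate}
The shears have time profiles of size $\Lambda^C$ and speed at most $CA/|S_a|\le C\delta$. Each new averaging receives a consecutive piece of the slot, of measure $|S_a|/(4N)$.

Let $F$ be $\Lambda^C$-Lipschitz. The first two operations send it to
\[
\mathbb E\,F\big(y+\xi-A\,\mathsf s(\lambda y_2+\lambda\xi_2)e_1\big),
\]
where $\xi$ is a sum of $N$ independent uniform translations. We have $|\xi|\le\lambda^{-5/8}$. Since $N(\lambda A_{q+1})^2=\lambda^{1/4}$, Fourier series show that the density of $\lambda\xi_2$ modulo one is $1+O(\lambda^{-1})$. The values of the triangle wave are uniformly distributed. So the result is within $\Lambda^C\lambda^{-1/4}$ of the horizontal average of $F$, and the four operations give $\mathcal A_AF$ with the same accuracy. All operations contract $L^\infty$, and there are at most $\Lambda$ slots. Hence
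\begin{equation}\label{Theta}
\|\Theta_{q+1}-\Theta_q\|_\infty\le\Lambda^C\lambda^{-1/4}\quad\text{outside the intervals }I_a\text{ and at their right endpoints}.
\end{equation}
Inside $I_a$ the total displacement is $O(A)$, so the difference is at most $C\delta$, by 4. There $\Theta_{q+1}$ is also within $\Lambda^C\lambda^{-1/4}$ of a $\Lambda^C\lambda$-Lipschitz function. It therefore varies by at most $\Lambda^C\lambda^{-1/8}$ on the scale $A_{q+1}$. Between consecutive new averagings there is at most one new shear and one old flow map.

Now we perturb $v_q$ three times. First add $\nabla^\perp((\chi\psi)(t,\Phi_q))$, where $\psi$ is the stream function of the new shears. This field is $O(\delta)$, and after adding it the identity in 2 holds with $\tilde W_{q+1}$. On its support $\Phi_q$ is transported by $v_q$, and $\psi$ and $\partial_t\psi$ are $O(\Lambda^C/\lambda)$. So by \eqref{stir} the stress remains $O(\delta)$, as does the oscillation of the energy.

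Second, apply Lemma~\ref{L:nash}(a), with frequency a large fixed power of $\lambda$, and set $\Phi_{q+1}=\Phi_q\circ\mathcal P^{-1}$. The identity in 2 is preserved. The new slots are the pieces chosen above, intersected with the rest times. They have measure at least $|S_a|/(16N)$, which exceeds $\lambda^{1/2}A_{q+1}$.

Third, apply Lemma~\ref{L:nash}(b), with a still larger power of $\lambda$. This perturbation is supported away from $\{|\Phi_{q+1,2}|\le\frac16\}$.

All the quantities that must be small at stage $q+1$ are now at most $\lambda^{-1/10}$. All those that must be bounded are at most $\Lambda_{q+1}:=\lambda^B$, for an absolute $B$. So 1--4 hold with $c=1/(10B)$. Moreover
\[
\|v_{q+1}-v_q\|_\infty\le C\delta_q^{1/2},\qquad\|\Phi_{q+1}-\Phi_q\|_\infty\le\lambda^{-1/5}.
\]

\subsection{Proof of Theorem~\ref{T2}}

The shears and averagings of each generation displace points by $O(\delta_q)$ in total. So $\Theta_q$ stays supported in $\{|y_2|\le\frac1{20}\}$, where $\chi=1$. By 2, the function $\theta_q=\Theta_q(t,\Phi_q)$ is transported by $v_q$ between the times $t_a$. It is $C\Lambda_q^3$-Lipschitz in space, and $\|\theta_{q+1}-\theta_q\|_\infty\le C\delta_q$.

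Since $\Lambda_{q+1}$ is a fixed power of $\Lambda_q$, interpolation shows that $v_q$ converges in a H\"older space. Its limit $v$ solves the planar Euler equations and has constant energy. Likewise $\theta_q$ converges uniformly to a function $\theta$ that is H\"older continuous in space, uniformly in time.

Let $\Xi$ be convex, and let $\varphi\ge0$ be a test function. Jensen's inequality gives $\Xi(\mathcal A_{A_q}\Theta)\le\mathcal A_{A_q}\Xi(\Theta)$. Since $\nabla\Phi_q^{-1}$ is bounded at the times $t_a$,
\[
\big\langle\partial_t\Xi(\theta_q)+\dv(v_q\Xi(\theta_q)),\varphi\big\rangle\le C\|\nabla\varphi\|_\infty\sum_aA_q\le C\delta_q\|\nabla\varphi\|_\infty .
\]
Letting $q\to\infty$ gives \eqref{entropy}. The choices $\Xi(\theta)=\pm\theta$ give the transport equation. Mollifying that equation in space shows that $\theta$ is also H\"older continuous in time. So $u=(v,\theta)$ is admissible.

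Finally, $\|\theta(0)\|_2=\|\Theta_{\rm in}\|_2$, while $\|\mathcal A_{A_0}\Theta_{\rm in}\|_2\le\|\Theta_{\rm in}\|_2-c'A_0^2$ for some $c'>0$. By \eqref{Theta}, $\|\theta(1)\|_2$ differs from $\|\mathcal A_{A_0}\Theta_{\rm in}\|_2$ by $o(A_0^2)$. Hence the energy of $u$ drops. \qed

\appendix
\section{Confinement estimate}\label{app}

\begin{proof}[Proof of Lemma~\ref{L:conf}]
The energy argument and the function $\psi$ below follow \cite{Me}, and the iteration on the mass follows \cite{MP}. Here $O_*$ hides a power of $P$.

By the maximum principle, $f_a$ and its periodization are at most $(\pi\eps^2)^{-1}$. Hence $\|v^\nu\|_\infty=O_*(\eps^{-1})$ and $\int|x-z_a|^4f_a=O_*(\eps^{-4})$. Let $r_0=\eps^{1/3}$, and let $m_a(r)$ be the mass of $f_a$ outside $B(z_a,r)$. We work on an interval on which $m_a(r_0)\le\eps^{20}$ for all $a$, and improve this bound. These tails contribute $O_*(\eps^5)$ to the velocities, energies and second moments below.

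Let $I$ be the supremum over that interval of $\max_a\int|x-z_a|^2f_a$. For $x=z_a+\xi$ with $|\xi|\le2r_0$, Taylor expansion gives
\begin{equation}\label{local}
v^\nu(x)=\Gamma_aK_0*f_a(x)+X_a+A_a\xi+O_*(|\xi|^2+I+\eps^5).
\end{equation}
Here $A_a$ is a trace-free matrix depending smoothly on $Z$. Integrating against $f_a$ gives $\dot z_a=X_a+O_*(I+\eps^5)$. Since $\nabla H\cdot X=0$, the Hamiltonian changes by $O_*(I+\eps^5)$. Also $|A_a|+|\dot A_a|=O_*(1)$.

\emph{The second moments.} Put $\mathcal E(f)=-\frac1{2\pi}\iint\log|x-y|f(x)f(y)$. Then
\[
\|v^\nu\|_2^2=\sum_a\Gamma_a^2\mathcal E(f_a)+2H+\text{const}+O_*(I+\eps^5),
\]
and the left side changes by $O_*(\nu\eps^{-2})=O_*(\eps^3)$. By Riesz's rearrangement inequality and the bound on $f_a$, the integral $\iint\mathbf 1_{|x-y|<r}f_af_a$ is at most its initial value for every $r$. That value is one when $r>2\eps$. Integrating against $dr/r$ gives
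\[
\mathcal E(f_a(0))-\mathcal E(f_a)\ge\frac1{2\pi}\iint\log_+\frac{|x-y|}{2\eps}\,f_af_a\ge0 .
\]
So each of these double integrals is $O_*(I+\eps^3)$. Since $2\int|x-z_a|^2f_a=\iint|x-y|^2f_af_a$, we obtain $I\le C\eps^2+O_*(r_0^2)(I+\eps^3)$. Hence $I\le C\eps^2$.

\emph{The tails.} Drop the index $a$, and use the coordinate $\xi$. Write $A\xi=i\nabla Q(\xi)$ with $Q$ a quadratic form, and put $\psi=\log|\xi|+2\pi Q/\Gamma$. Then $\nabla\psi$ is orthogonal to $\Gamma K_0+A\xi$, and $\partial_t\psi=O_*(|\xi|^2)$.

For $r\asymp r_0$ with $r\le r_0/2$, let $\phi$ be a smooth nondecreasing function of $\psi-\log r$ that vanishes for $|\xi|\le r$, extended by one for $|\xi|\ge2r$. By \eqref{local},
\[
\frac d{dt}\int\phi f=\Gamma\int\nabla\phi\cdot(K_0*f-K_0)\,f+O_*(r)\,m(r).
\]
Split $f=f_{\rm in}+f_{\rm out}$ at radius $r/2$. Since $f$ is centered, $K_0*f_{\rm in}-K_0=O(I/r^3)$ on the support of $\nabla\phi$. Symmetrizing the double integral gives
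\[
\Big|\int\nabla\phi\cdot(K_0*f_{\rm out})\,f_{\rm out}\Big|\le Cr^{-2}m(r/2)^2\le CIr^{-4}m(r/2).
\]
Initially $\int\phi f=0$. Therefore $\sup_tm(2r)\le O_*(\eps^{1/3})\sup_tm(r/2)$. Seventy iterations give $m(r_0)\le\eps^{21}$. By continuity the assumed bound holds on all of $[0,t^*]$, and the lemma follows.
\end{proof}

\end{document}
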